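\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newtheorem*{notation}{Notation}
\newtheorem*{organisation}{Organisation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The density of states with singular disorder]{Continuity of the density of states for the Anderson model with singular disorder in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the continuum Anderson model, we prove that the integrated density of states is log-H\"older continuous at all energies and in every dimension, with no regularity assumption on the single-site distribution. This settles the fourteenth of Simon's problems on Schr\"odinger operators in the case of the Anderson model. For Bernoulli disorder in dimensions four and higher, continuity was previously known only in the region of localization. The main step is a stability estimate under a change of the single-site distribution which remains effective in exponentially narrow energy windows.
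\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Continuity of the integrated density of states}
Consider the Schr\"odinger operator $-\Delta+V$ on $L^2(\R^d)$, where $V$ is a real random potential bounded by a deterministic constant. We assume that $V$ is \emph{stationary}, meaning that its law is invariant under translations by $\Z^d$. For an open cube $Q$, let $n(E,Q)$ be the number of Dirichlet eigenvalues of $-\Delta+V$ in $Q$ which are strictly less than $E$, counted with multiplicity. With $Q_L=(0,L)^d$, the integrated density of states is
\begin{equation}\label{e:IDS}
N(E)=\lim_{L\to\infty}N_L(E),\qquad N_L(E)=L^{-d}\,\E\, n(E,Q_L).
\end{equation}
For ergodic $V$, the expectation may be omitted in the limit; see \cite{KM}.

For the analogous operators on $\Z^d$, the function $N$ is always continuous \cite{CS2,DS}. In fact, Craig and Simon \cite{CS1,CS2} proved the log-H\"older estimate
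\begin{equation}\label{e:logHolder}
N(E+\eps)-N(E)\le \frac{C}{(\log\frac1\eps)^{\kappa}}\qquad (E\le E_0,\ 0<\eps\le\tfrac12)
\end{equation}
with $\kappa=1$, both on $\Z^d$ and on the real line. Continuity on $\R^d$ is Problem 14 in Simon's list \cite{Simon}. Bourgain and Klein \cite{BKl} established \eqref{e:logHolder} with $\kappa=\frac14$ for $d=2$ and $\kappa=\frac18$ for $d=3$. Their argument plays a dimension count against quantitative unique continuation. It requires $\frac{d}{d-1}>\frac43$, and so gives no information when $d\ge4$.

The basic example of a random Schr\"odinger operator is the Anderson model
\begin{equation}\label{e:Anderson}
V(x)=V_0(x)+\sum_{j\in\Z^d}\omega_j\,u(x-j).
\end{equation}
Here $u$ is real, bounded and compactly supported, and the $\omega_j$ are independent with a common law $\mu$ of bounded support. In the usual setting, $V_0$ is periodic, and $u$ is nonnegative and bounded away from zero on some ball. If $\mu$ has no atoms, the Wegner estimate of Combes--Hislop--Klopp \cite{CHK} then shows that $N$ is continuous. If $\mu$ has atoms, that estimate does not yield continuity. Building on the work of Bourgain--Kenig \cite{BKe} on the Bernoulli model, Germinet--Klein \cite{GK} proved \eqref{e:logHolder} for every $\mu$ other than a point mass, but only in an interval at the bottom of the spectrum where they establish localization. To our knowledge, for $d\ge4$ it has remained open whether $N$ can jump at other energies, even when the $\omega_j$ are fair coin tosses.

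We show that it cannot. The background $V_0$ may be any bounded stationary potential independent of $(\omega_j)_j$, and $u$ needs to be positive only near the edge of its support. Precisely, we assume that there exist $\lambda>0$, a nonempty bounded open set $U$, and a compact (possibly empty) set $K\subset U$ such that
\begin{equation}\label{e:edge}
u\ge\lambda\one_U\quad\text{on }\R^d\setminus K.
\end{equation}

\begin{theorem}\label{t:main}
Let $d\ge2$ and let $V$ be given by \eqref{e:Anderson}, where $u$ satisfies \eqref{e:edge} and $\mu$ is not a point mass. Then for every $E_0\in\R$ and every $\kappa<\frac12$, the estimate \eqref{e:logHolder} holds with some finite constant $C$. In particular, $N$ is continuous on $\R$.
\end{theorem}

The usual hypothesis on $u$ is the case $K=\emptyset$. Since $(u,\omega_j)$ may be replaced by $(-u,-\omega_j)$, the theorem also covers, for example, every nonzero continuous radial $u$ with finitely many changes of sign. The exponent does not depend on the dimension, and for these models it improves the exponents of \cite{BKl} when $d=2,3$.

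Hislop--Marx \cite{HM} and Shamis \cite{Shamis} studied how $N$ depends on $\mu$. For general laws, their pointwise estimates in the continuum are restricted to $d\le3$ because they rely on \cite{BKl}. Theorem \ref{t:main} gives such an estimate in every dimension. We write $N_\mu$ to display the law, and $W_1(\mu,\tilde\mu)$ for the least value of $\E|\omega-\tilde\omega|$ over all couplings of $\mu$ and $\tilde\mu$.

\begin{corollary}\label{c:law}
Under the assumptions of Theorem \ref{t:main}, let $A>0$, $E_0\in\R$ and $\kappa<\frac12$. Then there is a constant $C$ such that
\[
\sup_{E\le E_0}|N_\mu(E)-N_{\tilde\mu}(E)|\le C\big(\log\tfrac1\rho\big)^{-\kappa}
\]
whenever $0<\rho\le\frac12$ and $\tilde\mu$ is a probability measure on $[-A,A]$ with $W_1(\mu,\tilde\mu)\le\rho$.
\end{corollary}

\subsection{Stability under a change of law}
Although Corollary \ref{c:law} is deduced from continuity in the energy, the proof of Theorem \ref{t:main} runs in the opposite direction, and starts from a comparison of two laws.

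Suppose that a proportion $\delta$ of the couplings is altered. According to the spectral shift bounds of Hundertmark \emph{et al} \cite{HKNSV}, one alteration moves $O((\log\frac1\eps)^d)$ eigenvalues across a window of length $\eps$. Adding these contributions leads to an error of order $\delta(\log\frac1\eps)^d$, which is small when $\log\frac1\eps\ll\delta^{-1/d}$. Our second main result essentially squares this range. It needs no sign condition on $u$.

\begin{theorem}\label{t:stability}
Let $d\ge2$ and let $V$ be given by \eqref{e:Anderson}. Suppose that $0<\delta\le\frac12$, and that the probability measure $\mu'$ has a density with respect to $\mu$ taking values in $[1-\delta,1+\delta]$. Then
\begin{equation}\label{e:stability}
N_\mu(E)\le N_{\mu'}(E+\eps)+C\delta^{2/d}\big(\log\tfrac1\delta\big)^2\log\tfrac1\eps
\end{equation}
for all $E\le E_0$ and $0<\eps\le\frac12$. The constant $C$ depends only on $d$, $E_0$, the bound for $V$ and the support of $u$.
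\end{theorem}

Unique continuation detects an alteration of density $\delta$ once $\log\frac1\eps$ exceeds roughly $\delta^{-4/(3d)}$. Since $1<\frac43<2$, this scale lies outside the first range and inside the second.

\begin{organisation}
In Section \ref{section:prelims} we state the results we use and outline the argument. Theorem \ref{t:stability} is proved in Section \ref{section:stability}, and Theorem \ref{t:main} and Corollary \ref{c:law} in Section \ref{section:main}. Section \ref{section:remarks} treats some further models and describes what remains open.
\end{organisation}

\section{Preliminaries and overview}\label{section:prelims}

\subsection{Preliminaries}
All functions are real-valued. By the min-max principle, $n(E,Q)$ is the largest dimension of a subspace of $H^1_0(Q)$ on which the form
\begin{equation}\label{e:form}
q(f)=\int_Q|\nabla f|^2+(V-E)f^2
\end{equation}
is negative definite. It follows that $n(E,Q)\ge\sum_i n(E,Q^i)$ for disjoint subcubes $Q^i$ of $Q$. Comparison with the Dirichlet Laplacian gives $n(E,Q)\le C|Q|$ for $E$ in a bounded set. By stationarity, the limit \eqref{e:IDS} therefore exists, and
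\begin{equation}\label{e:super}
N_L(E)\le N(E)\le C\qquad(L=1,2,\dots).
\end{equation}

We use the following scale-free unique continuation estimate of Naki\'c--T\"aufer--Tautenhahn--Veseli\'c \cite[Section 2]{NTTV}, in its rescaled form. The exponent $\frac43$ goes back to \cite{BKe}.

\begin{theorem}[\cite{NTTV}]\label{t:UCP}
Let $L$ be an odd multiple of $G>0$, and let $0<\varrho<G/2$. Divide $Q_L$ into cubes of side $G$, and let $\mathcal B$ be a union of balls of radius $\varrho$, one contained in each of these cubes. Suppose that $V$ is bounded, $E\ge0$, and $f$ is a linear combination of Dirichlet eigenfunctions of $-\Delta+V$ in $Q_L$ with eigenvalues at most $E$. Then
\[
\int_{\mathcal B}f^2\ge\Big(\frac{\varrho}{G}\Big)^{C_d(1+G^{4/3}\|V\|_\infty^{2/3}+G\sqrt E)}\int_{Q_L}f^2,
\]
where $C_d$ depends only on $d$.
\end{theorem}

Our proofs apply to a larger class of potentials than \eqref{e:Anderson}. Let $(\omega_j)_{j\in\Z^d}$ be independent, with common law $\mu$ on a measurable space $S$. Let $\eta=(\eta_j)_{j\in\Z^d}$ be a stationary family of random elements of another measurable space, independent of $(\omega_j)_j$. We consider potentials of the form
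\begin{equation}\label{e:general}
V(\cdot+j)|_{Q_1}=v\big(\eta_j,(\omega_{j+k})_{|k|_\infty\le r}\big)\qquad(j\in\Z^d),
\end{equation}
where $r\ge0$ is an integer, and $v$ is a measurable map into $L^2(Q_1)$ whose values are uniformly bounded in $L^\infty(Q_1)$. These potentials are bounded and stationary. The model \eqref{e:Anderson} has this form with $\eta_j=V_0(\cdot+j)|_{Q_1}$.

\begin{notation}
We write $\|\cdot\|$ for the $L^2$ norm, and $n(E,Q;V)$ when the potential needs to be displayed. Since $N(E)=0$ for $E\le-\|V\|_\infty$, we may enlarge $E_0$ and consider only $|E|\le E_0$. The notation $X\lesssim Y$ stands for $X\le CY$. Constants may depend on $d$, $E_0$ and the model, but never on $E$, $\eps$, $\delta$ or the sizes of cubes.
\end{notation}

\subsection{Overview of our proofs}
We first show that a cube of side $L$ determines $N$ with energy resolution $\eps$, up to an error $O(L^{-1}\log\frac1\eps)$. Localization is not needed for this. A finite-rank penalty forces solutions to decay exponentially across a wall of thickness $\log\frac1\eps$, and its rank is comparable to the volume of the wall.

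Such a cube contains about $L^d$ random variables, so the laws $\mu$ and $\mu'$ cannot be told apart in it as long as $\delta L^{d/2}$ is small. Applying this observation to each term of a dyadic decomposition of the counting function gives Theorem \ref{t:stability}.

For Theorem \ref{t:main}, we choose $\mu'$ by raising a proportion $\delta$ of the couplings. By Theorem \ref{t:UCP}, this lifts the eigenvalues through a window whose length is exponentially small in $\delta^{-4/(3d)}$, up to logarithms. Theorem \ref{t:stability} says that few eigenvalues can cross such a window, so the window contains few eigenvalues.

The idea of combining unique continuation with the square-root fluctuations of independent variables is due to Bourgain and Kenig \cite{BKe}, who implement it through Sperner's lemma within a multiscale analysis. The finite-volume estimate above is what allows us to use it at all energies.

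\section{Proof of Theorem \ref{t:stability}}\label{section:stability}

We prove the following more general statement.

\begin{proposition}\label{p:stability}
Let $d\ge2$, let $V$ have the form \eqref{e:general}, and let $\mu'$ and $\delta$ be as in Theorem \ref{t:stability}. Then \eqref{e:stability} holds, with $C$ depending only on $d$, $r$, $E_0$ and the bound for $V$.
\end{proposition}

The deterministic ingredient is a converse to Dirichlet bracketing with an exponentially small loss of energy. Its proof uses Agmon's weighted energy method \cite{Agmon}.

\begin{lemma}\label{l:decouple}
For each $B\ge1$ there are constants $C$ and $T_0$, depending only on $d$ and $B$, with the following property. If $\|V-E\|_\infty\le B$, and $k,L,T$ are positive integers with $T\ge T_0$, then
\[
n(E,Q_{kL})\le\sum_{j\in\{0,\dots,k-1\}^d}n(E+e^{-T},Q_L+Lj)+CTk^dL^{d-1}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:decouple}]
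Let $\Omega=Q_{kL}$, and let $q$ be the form \eqref{e:form} on $H_0^1(\Omega)$. Put
\[
D(x)=\min_{1\le i\le d}\operatorname{dist}(x_i,L\Z),\qquad \Sigma=\{x\in\Omega:D(x)<T+1\}.
\]
Then $|D(x)-D(y)|\le|x-y|_\infty$. Up to a null set, $\Sigma$ is a union of unit cubes, and $|\Sigma|\le2d(T+1)k^dL^{d-1}$.

Fix a positive integer $m$ with $m^2\ge B+5$, and divide $\Sigma$ into cubes $c$ of side $1/m$. Let $P$ be the orthogonal projection in $L^2(\Omega)$ onto the span of the functions $\one_c$, so that $\operatorname{rank}P=m^d|\Sigma|$. Define
\[
\tilde q(f)=q(f)+m^2\|Pf\|^2,\qquad X=\{w\in H^1_0(\Omega):w=0\text{ a.e.\ outside }\Sigma\}.
\]
For $w\in X$, the Poincar\'e inequality in each cube $c$ gives $\|w-Pw\|\le(\pi m)^{-1}\|\nabla w\|$. Thus $m^2\|w\|^2\le\pi^{-2}\|\nabla w\|^2+m^2\|Pw\|^2$, and
\begin{equation}\label{e:coercive}
\tilde q(w)\ge\tfrac12\|\nabla w\|^2+5\|w\|^2\qquad(w\in X).
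\end{equation}

Let $F$ be the intersection of $\ker P$ with the span of the Dirichlet eigenfunctions in $\Omega$ whose eigenvalues are less than $E$. Then $\tilde q$ is negative definite on $F$, and
\begin{equation}\label{e:dimF}
\dim F\ge n(E,\Omega)-m^d|\Sigma|.
\end{equation}
By \eqref{e:coercive}, the closed subspace $X$ is a Hilbert space under $\tilde q$. Hence for each $f\in F$ there is a unique $h\in X$, depending linearly on $f$, such that $g=f-h$ satisfies
\begin{equation}\label{e:solution}
\tilde q(g,w)=0\qquad(w\in X).
\end{equation}
For $f\ne0$ we have
\begin{equation}\label{e:negative}
q(g)\le\tilde q(g)=\tilde q(f)-\tilde q(h)<0,
\end{equation}
and in particular $g\ne0$.

We claim that $g$ is exponentially small in the middle of $\Sigma$. Set
\[
\psi=\min\{T,(T+1-D)_+\},\qquad\phi=e^\psi-1.
\]
The Lipschitz function $\phi$ vanishes on $\Omega\setminus\Sigma$, so $\phi g$ and $\phi^2g$ belong to $X$. Subtracting $\tilde q(g,\phi^2g)=0$ from $\tilde q(\phi g)$, we obtain
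\[
\tilde q(\phi g)=\int_\Omega|\nabla\phi|^2g^2-\sum_c\frac{m^2}{2|c|}\int_c\int_c(\phi(x)-\phi(y))^2g(x)g(y)\,\mathrm dx\,\mathrm dy.
\]
Here $|\nabla\phi|\le e^\psi$. For $x,y\in c$ we have $|\psi(x)-\psi(y)|\le1/m$, and hence
\[
(\phi(x)-\phi(y))^2=4\sinh^2\Big(\frac{\psi(x)-\psi(y)}2\Big)e^{\psi(x)}e^{\psi(y)}\le2m^{-2}e^{\psi(x)}e^{\psi(y)}.
\]
The Cauchy--Schwarz inequality in each $c$ now yields
\[
\tilde q(\phi g)\le2\|e^\psi g\|^2\le4\|\phi g\|^2+4\|g\|^2.
\]
Together with \eqref{e:coercive}, this gives $\frac12\|\nabla(\phi g)\|^2+\|\phi g\|^2\le4\|g\|^2$. Since $\phi=e^T-1\ge\frac12e^T$ on the open set $\{D<1\}$, we conclude that
\begin{equation}\label{e:decay}
\int_{\{D<1\}}|\nabla g|^2+g^2\le32e^{-2T}\|g\|^2.
\end{equation}

Finally, let $\chi=\min\{1,D\}$. This Lipschitz function vanishes on the faces of the cubes $Q_L+Lj$, so $\chi g\in\bigoplus_jH^1_0(Q_L+Lj)$. Also $\chi g=g$ outside $\{D<1\}$. By \eqref{e:decay},
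\[
q(\chi g)\le q(g)+32(B+2)e^{-2T}\|g\|^2,\qquad\|\chi g\|^2\ge(1-32e^{-2T})\|g\|^2.
\]
If $T_0$ is large enough, these bounds and \eqref{e:negative} show that $\chi g\neq0$ and $q(\chi g)<e^{-T}\|\chi g\|^2$ for every nonzero $f\in F$. The map $f\mapsto\chi g$ is linear, so the min-max principle gives
\[
\dim F\le\sum_jn(E+e^{-T},Q_L+Lj).
\]
The lemma follows from \eqref{e:dimF}.
\end{proof}

Let $V$ be any bounded stationary potential. In Lemma \ref{l:decouple}, take $T$ to be the least integer not smaller than $\max\{T_0,\log\frac1\eps\}$. Taking expectations, dividing by $(kL)^d$ and letting $k\to\infty$, we obtain
\begin{equation}\label{e:finite}
N(E)\le N_L(E+\eps)+\frac CL\log\frac1\eps\qquad(L=1,2,\dots,\ 0<\eps\le\tfrac12).
\end{equation}
The constant depends only on $d$ and on bounds for $V$ and $|E|$.

\begin{proof}[Proof of Proposition \ref{p:stability}]
Write $\mathrm d\mu'=(1+\delta b)\,\mathrm d\mu$, where $|b|\le1$ and $\int b\,\mathrm d\mu=0$. A prime will indicate that the $\omega_j$ have law $\mu'$. Let $C_1=3(1+2r)^{d/2}$, and let $I$ be the largest positive integer such that
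\begin{equation}\label{e:I}
C_1\delta\sqrt I\,2^{Id/2}\le1.
\end{equation}
If there is no such integer, then $\delta\gtrsim1$ and \eqref{e:stability} follows from \eqref{e:super}. Otherwise $I\lesssim\log\frac1\delta$, and the maximality of $I$ gives
\begin{equation}\label{e:Ibound}
I2^{-I}\lesssim\delta^{2/d}I^{1+1/d}\lesssim\delta^{2/d}\big(\log\tfrac1\delta\big)^2.
\end{equation}

We decompose the counting function dyadically. Set $X_0=n(E+\eps,Q_1)$ and
\[
X_i=2^{-id}\Big(n(E+\eps,Q_{2^i})-\sum_{j\in\{0,1\}^d}n(E+\eps,Q_{2^{i-1}}+2^{i-1}j)\Big)\qquad(1\le i\le I).
\]
Then $0\le X_i\le C$. With $a_i=N_{2^i}(E+\eps)$ and $a_{-1}=0$, stationarity gives $\E X_i=a_i-a_{i-1}$. The same identity for $\mu'$, together with \eqref{e:super}, gives
\begin{equation}\label{e:telescope}
\sum_{i=0}^I\E'X_i=N'_{2^I}(E+\eps)\le N'(E+\eps).
\end{equation}

The variable $X_i$ depends only on $\eta$ and on the $\omega_j$ with $j$ in a set $\Lambda_i$ of cardinality $M_i\le(1+2r)^d2^{id}$. Therefore
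\[
\E'X_i=\E[Z_iX_i],\qquad Z_i=\prod_{j\in\Lambda_i}(1+\delta b(\omega_j)).
\]
Since $\log(1+x)\ge x-x^2$ for $|x|\le\frac12$, we have
\[
Z_i\ge1+\log Z_i\ge1+\delta\sum_{j\in\Lambda_i}b(\omega_j)-\delta^2M_i.
\]
By Hoeffding's inequality \cite{Hoeffding}, the sum on the right is at least $-\sqrt{2IM_i}$ outside an event of probability at most $e^{-I}$. Moreover, $\delta\sqrt{M_i}\le1$ by \eqref{e:I}. Thus, outside that event,
\[
Z_i\ge1-3\delta\sqrt{IM_i}\ge1-2^{(i-I)d/2}\ge1-2^{i-I},
\]
where we used \eqref{e:I} again, and then $d\ge2$. As $0\le X_i\le C$, it follows that
\[
\E'X_i\ge(1-2^{i-I})(a_i-a_{i-1})-Ce^{-I}.
\]
Inserting this in \eqref{e:telescope} and summing by parts, we find
\[
N'(E+\eps)\ge\sum_{i=0}^{I-1}2^{i-I}a_i-C(I+1)e^{-I}.
\]
By \eqref{e:finite}, $a_i\ge N(E)-C2^{-i}\log\frac1\eps$. Consequently
\[
N'(E+\eps)\ge(1-2^{-I})N(E)-CI2^{-I}\log\tfrac1\eps,
\]
and \eqref{e:stability} follows from \eqref{e:super} and \eqref{e:Ibound}.
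\end{proof}

\begin{proof}[Proof of Theorem \ref{t:stability}]
The potential \eqref{e:Anderson} has the form \eqref{e:general}, with $r$ determined by the support of $u$. Hence Proposition \ref{p:stability} applies.
\end{proof}

\begin{remarks}
(I) No mixing property of $\eta$ was used, because the likelihood ratios $Z_i$ do not involve $\eta$. This is why the background in \eqref{e:Anderson} can be arbitrary.

(II) It matters that the error in \eqref{e:finite} is linear in $\log\frac1\eps$. In the next section $\log\frac1\eps$ will be roughly $L^{2/3}$, so an error $L^{-1}(\log\frac1\eps)^a$ would be of no use for $a\ge\frac32$.
\end{remarks}

\section{Proofs of Theorem \ref{t:main} and Corollary \ref{c:law}}\label{section:main}

In this section we take $r=0$ in \eqref{e:general}, so that $V(\cdot+j)|_{Q_1}=v(\eta_j,\omega_j)$. We assume that there exist $\lambda>0$, a nonempty open set $U\subset Q_1$, a compact set $K\subset U$, and disjoint sets $S_-,S_+\subset S$ of positive $\mu$-measure, such that
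\begin{equation}\label{e:switch}
v(y,s_+)-v(y,s_-)\ge\lambda\one_U\quad\text{on }Q_1\setminus K
\end{equation}
for all $s_\pm\in S_\pm$ and every value $y$ of the background.

\begin{proposition}\label{p:main}
Under these assumptions, \eqref{e:logHolder} holds for $d\ge2$ and every $\kappa<\frac12$.
\end{proposition}

\subsection{Monotonicity up to finite rank}
Replacing $s_-$ by $s_+$ may lower the potential on $K$. The next lemma shows that this affects only a bounded number of eigenvalues per site. It is immediate from the min-max principle when $K=\emptyset$. Monotonicity modulo a finite-dimensional space is familiar from work of Harrach--Pohjola--Salo \cite{HPS} on inverse problems. The decisive role of the sign near the edge of the support is known for Toeplitz operators; see Pushnitski--Rozenblum \cite{PR}.

We write $U_j=U+j$ and $K_j=K+j$.

\begin{lemma}\label{l:monotone}
For each $B\ge\lambda$ there is an integer $R$, depending only on $B,\lambda,U$ and $K$, with the following property. Let $J\subset\{0,\dots,L-1\}^d$, and let $V$ and $V'$ satisfy $|V-E|\le B$ and $|V'-E|\le B$ on $Q_L$. Suppose that
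\[
V'-V\ge\lambda\sum_{j\in J}\one_{U_j}\quad\text{on }Q_L\setminus\bigcup_{j\in J}K_j.
\]
Then, with $V''=V+\frac\lambda2\sum_{j\in J}\one_{U_j}$, we have
\[
n(E,Q_L;V')\le n(E,Q_L;V'')+R\,\#J.
\]
\end{lemma}

\begin{proof}
Let $q'$ and $q''$ be the forms \eqref{e:form} for $V'$ and $V''$. Given $f\in H^1_0(Q_L)$ and $j\in J$, let $h_j$ be the projection of $f$ onto $H^1_0(U_j)$ with respect to the Dirichlet inner product. Put $g=f-\sum_jh_j$. The sets $U_j$ are disjoint, so $g$ is harmonic in each of them and
\begin{equation}\label{e:pythagoras}
\|\nabla f\|^2=\|\nabla g\|^2+\sum_{j\in J}\|\nabla h_j\|^2.
\end{equation}

Choose $\tau>0$ with $3B\tau\le\lambda/4$ and $(B+4B^2/\lambda)\tau\le1$. The embedding $H^1_0(U)\subset L^2(U)$ is compact. By interior estimates, so is the restriction map from the harmonic functions in $L^2(U)$ to $L^2(K)$. A compact operator has arbitrarily small norm on a suitable subspace of finite codimension. Hence there is an integer $R$ such that, for each $j$, at most $R$ linear conditions on $f$ ensure that
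\begin{equation}\label{e:conditions}
\|h_j\|^2\le\tau\|\nabla h_j\|^2,\qquad\int_{K_j}g^2\le\tau\int_{U_j}g^2.
\end{equation}

Suppose that \eqref{e:conditions} holds for all $j\in J$. On $U_j$ we have
\[
(V'-E)(f^2-g^2)\ge-B(2|g||h_j|+h_j^2)\ge-\frac\lambda4g^2-\Big(B+\frac{4B^2}\lambda\Big)h_j^2,
\]
while $f=g$ outside these sets. By \eqref{e:pythagoras} and the first bound in \eqref{e:conditions},
\[
q'(f)\ge q'(g)-\frac\lambda4\sum_{j\in J}\int_{U_j}g^2.
\]
Moreover, $V'-V\ge\sum_j(\lambda\one_{U_j}-3B\one_{K_j})$. The second bound in \eqref{e:conditions} therefore gives
\[
\int_{Q_L}(V'-V)g^2\ge\frac{3\lambda}4\sum_{j\in J}\int_{U_j}g^2.
\]
Combining the last two estimates, we obtain $q'(f)\ge q''(g)$.

Now take a subspace of dimension $n(E,Q_L;V')$ on which $q'$ is negative definite, and impose the conditions above. This lowers the dimension by at most $R\,\#J$. For every nonzero $f$ which remains, $q''(g)<0$. Thus the linear map $f\mapsto g$ is injective there, and $q''$ is negative definite on its range.
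\end{proof}

\subsection{Proof of Proposition \ref{p:main}}
Let $G$ be a large odd integer, and set
\[
L=G^2,\qquad\delta=G^{-d}(\log G)^2,\qquad p=\min\{\mu(S_-),\mu(S_+)\}.
\]
Let $\mu_\pm$ be the measure $\mu$ conditioned on $S_\pm$, and define
\[
\mu'=\mu+p\delta(\mu_+-\mu_-).
\]
This is a probability measure whose density with respect to $\mu$ lies in $[1-\delta,1+\delta]$. As before, primes refer to $\mu'$.

We couple the two models, using the same $\eta$ for both. Mark each site independently with probability $p\delta$. At a marked site, draw $\omega_j$ from $\mu_-$ and $\omega_j'$ from $\mu_+$. At an unmarked site, draw a common value $\omega_j=\omega'_j$ from $(\mu-p\delta\mu_-)/(1-p\delta)$. Then $\omega_j$ has law $\mu$ and $\omega_j'$ has law $\mu'$.

Let $J$ be the set of marked sites in $\{0,\dots,L-1\}^d$. By \eqref{e:switch}, the coupled potentials $V$ and $V'$ satisfy the hypothesis of Lemma \ref{l:monotone} with this set $J$. We may use a single $B$ for all energies in $[-E_0-2,E_0+2]$.

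Divide $Q_L$ into $G^d$ cubes of side $G$. Let $\mathcal G$ be the event that each of them contains a cell $Q_1+j$ with $j\in J$. Its complement has probability at most
\begin{equation}\label{e:bad}
G^d(1-p\delta)^{G^d}\le G^de^{-p(\log G)^2}\lesssim G^{-1}.
\end{equation}
Fix a ball contained in $U$. On $\mathcal G$, each cube of side $G$ contains a translate of this ball lying in $\bigcup_{j\in J}U_j$. We apply Theorem \ref{t:UCP} to the potential $V''$ of Lemma \ref{l:monotone}. It provides a constant $C_2\ge1$ such that, with
\[
\eps_G=\exp(-C_2G^{4/3}\log G),
\]
we have on $\mathcal G$
\[
\int_{Q_L}(V''-V)f^2\ge3\eps_G\|f\|^2
\]
for every linear combination $f$ of Dirichlet eigenfunctions of $-\Delta+V''$ with eigenvalues at most $E_0+2$.

Let $|E|\le E_0$. On the span of those eigenfunctions whose eigenvalues are less than $E+3\eps_G$, the last inequality shows that the form \eqref{e:form} for $V$ and $E$ is negative definite. Hence $n(E+3\eps_G,Q_L;V'')\le n(E,Q_L;V)$ on $\mathcal G$. Lemma \ref{l:monotone} then gives
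\[
n(E+3\eps_G,Q_L;V')\le n(E,Q_L;V)+R\,\#J\qquad\text{on }\mathcal G.
\]
Outside $\mathcal G$, the left-hand side is at most $CL^d$. Taking expectations, and using \eqref{e:bad} and $\E\,\#J=p\delta L^d$, we obtain
\begin{equation}\label{e:lift}
N'_L(E+3\eps_G)\le N_L(E)+CG^{-1}.
\end{equation}

Since $d\ge2$, we have $\delta^{2/d}(\log\frac1\delta)^2\lesssim G^{-2}(\log G)^4$. Thus, at $\eps=\eps_G$, the error terms in \eqref{e:stability} and \eqref{e:finite} are both $O(G^{-2/3}(\log G)^5)$. Applying in turn Proposition \ref{p:stability}, the estimate \eqref{e:finite} for $\mu'$, and \eqref{e:lift} with \eqref{e:super}, we get
\begin{align*}
N(E+\eps_G)&\le N'(E+2\eps_G)+CG^{-2/3}(\log G)^5\\
&\le N_L'(E+3\eps_G)+CG^{-2/3}(\log G)^5\\
&\le N(E)+CG^{-2/3}(\log G)^5.
\end{align*}

Given a small $\eps>0$, take the largest odd $G$ with $\eps_G\ge\eps$. Then $\log\frac1\eps\lesssim G^{4/3}\log G$. As $N$ is nondecreasing, for $0<\kappa<\frac12$ we conclude that
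\[
N(E+\eps)-N(E)\lesssim G^{-2/3}(\log G)^5\le C_\kappa\big(\log\tfrac1\eps\big)^{-\kappa}.
\]
For $\eps$ bounded away from zero, the estimate follows from \eqref{e:super}.\qed

\subsection{Proof of Theorem \ref{t:main}}
We reduce to Proposition \ref{p:main} by absorbing most of the sites into the background. Choose an even integer $M$ so large that $(-M/2,M/2)^d$ contains $U$ and the support of $u$. Let $z=(M/2,\dots,M/2)$, and call the sites $Mj+z$, $j\in\Z^d$, \emph{central}.

The rescaled potential $\widetilde V(x)=M^2V(Mx)$ satisfies
\[
\widetilde V(x+j)=\eta_j(x)+M^2\omega_{Mj+z}\,u(Mx-z)\qquad(x\in Q_1),
\]
where $\eta_j$ collects the contributions of $V_0$ and of the sites which are not central. The family $(\eta_j)_j$ is stationary, uniformly bounded, and independent of the central couplings. Hence $\widetilde V$ has the form \eqref{e:general} with $r=0$ and $S=\operatorname{supp}\mu$.

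Since $\mu$ is not a point mass, there are numbers $a_-<a_+$ such that
\[
S_-=S\cap(-\infty,a_-],\qquad S_+=S\cap[a_+,\infty)
\]
both have positive measure. By \eqref{e:edge}, the condition \eqref{e:switch} holds with $\lambda$, $U$ and $K$ replaced by $M^2(a_+-a_-)\lambda$, $(U+z)/M$ and $(K+z)/M$. Finally, the integrated density of states of $\widetilde V$ satisfies $\widetilde N(M^2E)=M^dN(E)$. The theorem now follows from Proposition \ref{p:main}.\qed

\subsection{Proof of Corollary \ref{c:law}}
By \eqref{e:super}, we may assume that $\rho$ is small. Couple $\mu$ and $\tilde\mu$ independently at each site so that $\E|\omega_j-\tilde\omega_j|\le\rho$, and let $V$ and $\tilde V$ be the resulting potentials with the same background. Put $L=\lceil(\log\frac1\rho)^2\rceil$.

We have $\E\|V-\tilde V\|_{L^\infty(Q_L)}\lesssim\rho L^d$. By Markov's inequality, $|V-\tilde V|\le\sqrt\rho$ on $Q_L$ outside an event of probability $O(\sqrt\rho L^d)$. Applying \eqref{e:finite} with $\eps=\sqrt\rho$, then the min-max principle, and then \eqref{e:super}, we obtain
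\[
N_{\tilde\mu}(E)\le N_\mu(E+2\sqrt\rho)+C\sqrt\rho L^d+\frac CL\log\frac1\rho\le N_\mu(E+2\sqrt\rho)+\frac{C}{\log\frac1\rho}.
\]
Interchanging the two laws gives
\[
N_{\tilde\mu}(E)\ge N_\mu(E-2\sqrt\rho)-\frac C{\log\frac1\rho}.
\]
It remains to apply Theorem \ref{t:main} to $N_\mu$.\qed

\section{Additional remarks}\label{section:remarks}

\subsection{Correlated couplings}
The reduction to central sites needs only conditional independence. For instance, the couplings may come from the Ising model at any positive temperature.

\begin{proposition}\label{p:Gibbs}
Theorem \ref{t:main} remains true if the couplings in \eqref{e:Anderson} take values in $\{0,1\}$ and are distributed according to a translation-invariant Gibbs measure for a bounded, translation-invariant interaction of finite range.
\end{proposition}

\begin{proof}
In the proof of Theorem \ref{t:main}, take $M$ larger than twice the range of the interaction as well. Conditionally on the other couplings, the central ones are then independent. The coupling at $Mj+z$ equals $1$ with a probability $p_j$ which is a fixed function of its neighbours, and $p_j\in[p_*,1-p_*]$ for some $p_*>0$.

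We may therefore realize this coupling as $\one_{\{\xi_j>1-p_j\}}$, where the $\xi_j$ are uniform on $[0,1]$ and independent of each other and of the remaining data. Include $p_j$ in $\eta_j$, and use the $\xi_j$ as the independent variables in \eqref{e:general}. Then \eqref{e:switch} holds with $S_-=[0,p_*]$ and $S_+=(1-p_*,1]$, and Proposition \ref{p:main} applies.
\end{proof}

\subsection{Other random potentials}
Proposition \ref{p:main} does not require linear dependence on the random variables. We give two examples in which the same rescaling proves \eqref{e:logHolder} for $d\ge2$ and $\kappa<\frac12$, with $K=\emptyset$.

The first is the breather potential $\sum_j\one_{B(j,\omega_j)}$, where the radii are independent, identically distributed, bounded and not constant. Here $S_-$ and $S_+$ consist of the radii at most $a_-$ and at least $a_+$, and $U$ corresponds to the annulus $\{a_-<|x|<a_+\}$.

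The second is the indicator function of the union of unit balls centred at the points of a homogeneous Poisson process. Take $M=10$, and let the $j$th variable be the configuration within distance $3$ of the $j$th central site. Then $S_-$ consists of the empty configuration, and $S_+$ of the configurations with a point within distance $\frac12$ of that site.

\subsection{Further discussion}
We close with three questions which our results leave open.

\smallskip
(I) (General ergodic potentials) Simon's problem concerns all ergodic potentials, and we do not resolve it in that generality. Theorem \ref{t:main} shows that adding Bernoulli impurities, however weak or dilute, to any bounded stationary potential produces a continuous integrated density of states. Our constants degenerate as the impurities are removed.

\smallskip
(II) (The sign condition) Theorem \ref{t:stability} holds for every bounded, compactly supported $u$, but Lemma \ref{l:monotone} needs a definite sign near the edge of the support. Single-site potentials of dipole type, for example, are not covered by Theorem \ref{t:main}.

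\smallskip
(III) (The exponent) The threshold $\frac12$ arises as $\frac2\gamma-1$, where $\gamma=\frac43$ is the exponent in Theorem \ref{t:UCP}. We do not claim that it is optimal. It would be interesting to know whether the Craig--Simon exponent $\kappa=1$ holds at all energies for the continuum Bernoulli model.

\end{document}
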